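\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\s}{\mathfrak{s}}
\DeclareMathOperator{\rk}{rk}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\title{Alternating Knots of Square-Free Determinant and Finite
Concordance Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Two oriented knots in $S^3$ are {\em concordant} when they cobound a
smooth annulus in $S^3\times[0,1]$. Concordance classes form an abelian
group $\C$ under connected sum. Its zero is the class of slice knots, and
the negative of $K$ is $-K$, the mirror image with reversed orientation. A
knot isotopic to its negative is {\em negative amphichiral}, and has order
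at most two. No other source of torsion is known. Fox and Milnor asked
whether $\C$ contains torsion of order greater than two \cite{FM}, and
Gordon asked whether every class of order two contains a negative
amphichiral knot \cite{Go}. In this paper we answer both questions, up to
mutation, for alternating knots of square-free determinant.

Livingston and Naik proved that a knot has infinite order if a prime
congruent to 3 modulo 4 divides its determinant exactly once \cite{LN}.
Knots of algebraic order two have been harder to treat. Tamulis showed
that the $k$--twisted doubles of the unknot with $k\geq3$ and $4k+1$ prime
have infinite order, and he ruled out order two for eighteen further knots
by computing twisted Alexander polynomials \cite{T}. Jabuka and Naik
\cite{JN}, Grigsby, Ruberman and Strle \cite{GRS}, and Collins \cite{Co}
went on to bound or determine the orders of many tabulated knots, by a
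separate calculation for each. Lisca found the order of every two--bridge
knot, along with all relations among lens spaces under rational homology
cobordism \cite{Li}.

We prove that {\em if an alternating knot of square-free determinant has
finite order in $\C$, then one of its mutants is negative amphichiral}
(Theorem \ref{Amph}). If such a knot has no essential Conway sphere, it
therefore has finite order exactly when it is negative amphichiral. If its
crossing number is odd, it has infinite order. We also find all relations
among the double branched covers of these knots (Theorem \ref{Relations}),
and deduce that the prime ones, suitably chosen from each class under
mutation and reflection, are a basis of a direct summand
$\Z^\infty\oplus\Z_2^\infty$ of $\C$.

The first section applies to all knots. We show that the Heegaard Floer
correction terms of the double branched cover have a unique factorization
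property. It yields a homomorphism from $\C$ to a direct sum of copies of
$\Z$ and $\Z_2$, and it shows that if the correction terms obstruct
$K\#K$ from being slice, then $K$ has infinite order. Alternating knots
occupy the second section. The essential earlier result there is Greene's
theorem that the correction terms determine an alternating knot up to
mutation \cite{Gr}. We add that they do not factor when the knot is prime,
and we construct the amphichiral mutant.

The questions of Fox and Milnor and of Gordon remain open in general. Our
methods are smooth, and they cannot tell mutants apart, so they do not
decide the order of a chiral knot that has an amphichiral mutant. Some
condition on the determinant is needed, since the stevedore's knot is
alternating, chiral and slice.

\section{Weighted Linking Forms}

A {\em weighted form} is a pair $X=(H,f)$, where $H$ is a finite abelian
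group of odd order and $f\colon H\to\Q$ is a function with $f(0)=0$, such
that
\[ b(x,y)=\tfrac12\big(f(x+y)-f(x)-f(y)\big)\in\Q/\Z \]
is a nonsingular bilinear form. An isomorphism is a group isomorphism
preserving $f$. Direct sums are defined by adding the functions, and
$-X=(H,-f)$. Nonsingularity has a consequence that we use twice:
\begin{equation}\label{NoPeriod}
\text{if } f(x+z)=f(x) \text{ for all } x\in H, \text{ then } z=0.
\end{equation}
Orthogonal complements are taken with respect to $b$. A {\em metabolizer}
of $X$ is a subgroup $P=P^\perp$ on which $f$ vanishes, and $X$ is {\em
metabolic} if it has one. For instance, the diagonal is a metabolizer of
$X\oplus-X$. These definitions are modelled on Gilmer's treatment of
Casson--Gordon invariants \cite{Gi}.

Let $\Sigma(K)$ be the double branched cover of a knot $K$. The group
$H=H^2(\Sigma(K))$ has odd order $\det K$, so $\Sigma(K)$ has a unique
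spin structure $\s_0$. Put
\[ f(x)=d(\Sigma(K),\s_0+x)-d(\Sigma(K),\s_0), \]
where $d$ is the correction term of Ozsv\'ath and Szab\'o. We need three
of its properties, all from \cite{OS1}.
\begin{enumerate}
\item It adds under connected sum and changes sign with orientation.
\item If $(Y,\s)$ bounds the spin$^c$ four--manifold $(V,\mathfrak t)$,
then $d(Y,\s)$ is congruent to $(c_1(\mathfrak t)^2-\sigma(V))/4$ modulo
2.
\item It vanishes on every spin$^c$ structure that extends over a smooth
rational homology ball.
\end{enumerate}
By the second property, $b$ is the linking form up to sign, so
$X(K)=(H,f)$ is a weighted form. By the first, $X(K\#J)=X(K)\oplus X(J)$
and $X(-K)=-X(K)$. Suppose $\Sigma(K)$ bounds a rational homology ball, as
it does if $K$ is slice. The spin$^c$ structures that extend over the ball
form a coset of a subgroup $P=P^\perp$. This coset is invariant under
conjugation and $|H|$ is odd, so it contains $\s_0$. Hence
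$d(\Sigma(K),\s_0)=0$ and $X(K)$ is metabolic.

Call a subgroup $U\subset U^\perp$ {\em removable} if $f(x+u)=f(x)$ for
all $x\in U^\perp$ and $u\in U$. Then $X/U=(U^\perp/U,f)$ is a weighted
form. For every weighted form $Y$,
\begin{equation}\label{Remove}
X\oplus Y \text{ is metabolic if and only if } X/U\oplus Y
\text{ is metabolic.}
\end{equation}
Indeed, $U$ is also removable in $X\oplus Y$, so we may assume $Y=0$. If
$P$ is a metabolizer of $X$, then $f$ vanishes on $P'=(P\cap U^\perp)+U$,
and $(P')^\perp=(P+U)\cap U^\perp=P'$. So $P'/U$ is a metabolizer of
$X/U$. Conversely, the preimage in $U^\perp$ of a metabolizer of $X/U$ is
a metabolizer of $X$.

We say that $X$ is {\em minimal} if it has no nonzero removable subgroup.
Summands of minimal forms are minimal. If $|H|$ is square-free then $X$ is
minimal, because $U\subset U^\perp$ implies that $|U|^2$ divides $|H|$. A
form is {\em prime} if it is minimal, nonzero, and not a direct sum of two
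nonzero forms.

\begin{thm}\label{Pairing}
A direct sum of prime weighted forms $X_1,\dots,X_n$ is metabolic if and
only if the indices can be partitioned into pairs $\{i,j\}$ with
$X_j\cong-X_i$.
\end{thm}

The use of characters below is in the spirit of Ward and Wood's proof of
the MacWilliams equivalence theorem for codes \cite{WW}.

\begin{proof}
Such a pairing clearly gives a metabolizer. For the converse, write
$X_i=(H_i,f_i)$, and let $P\subset\bigoplus H_i$ be a metabolizer.

We first show that $U=P\cap H_i$ is zero. Since $P=P^\perp$, the
orthogonal complement in $H_i$ of the projection of $P$ to $H_i$ is $U$.
So that projection is the complement $U^\perp$ of $U$ in $H_i$, and it
contains $U$. Given $x\in U^\perp$ and $u\in U$, choose $p\in P$ with
$p_i=x$. The function $\sum f_j$ vanishes at both $p$ and $p+u$, so
$f_i(x+u)=f_i(x)$. Thus $U$ is removable, and $U=0$.

For $j\neq i$ let
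\[ V_{ij}=\{a\in H_i \mid a+a'\in P \text{ for some } a'\in H_j\}. \]
If $i$, $j$, $k$ are distinct, then $V_{ij}$ is orthogonal to $V_{ik}$.
For if $a+a'$ and $c+c'$ lie in $P$, with $a,c\in H_i$, $a'\in H_j$ and
$c'\in H_k$, then $0=b(a+a',c+c')=b(a,c)$.

Let $\chi_a(x)=\exp(2\pi\sqrt{-1}\,b(a,x))$, and expand each $f_i$ in
characters:
\[ f_i=\sum_{a\in H_i}c_i(a)\chi_a. \]
The sum $\sum_i\sum_a c_i(a)\chi_a$ vanishes on $P$. Two characters
$\chi_a$ and $\chi_{a'}$ agree on $P$ exactly when $a-a'\in P$. Suppose
$c_i(a)\neq0$ with $a\neq0$. Distinct characters of $P$ are linearly
independent, so another term of the sum, coming from some $a'\in H_j$,
must have $a-a'\in P$. Since $P\cap H_i=0$ we have $j\neq i$, and so
$a\in V_{ij}$. Therefore
\begin{equation}\label{Support}
f_i \text{ is a linear combination of the } \chi_a \text{ with }
a\in\bigcup_{j\neq i}V_{ij}.
\end{equation}

If $z\in H_i$ is orthogonal to every $V_{ij}$, then (\ref{Support}) shows
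that $f_i$ is invariant under translation by $z$, and $z=0$ by
(\ref{NoPeriod}). Hence the subgroups $V_{ij}$ generate $H_i$. They are
mutually orthogonal and $b$ is nonsingular, so $H_i$ is their direct sum
and $b$ is nonsingular on each. For $a\in V_{ij}$, the value $\chi_a(x)$
depends only on the $V_{ij}$--component of $x$. From (\ref{Support}) and
$f_i(0)=0$ we conclude that
\[ X_i=\bigoplus_{j\neq i}(V_{ij},f_i). \]

As $X_i$ is prime, there is exactly one $j$ with $V_{ij}\neq0$, and for it
$V_{ij}=H_i$. Because $P$ meets $H_i$ and $H_j$ trivially, the relation
$a+a'\in P$ defines an isomorphism $a\mapsto a'$ from $V_{ij}$ to
$V_{ji}$. Thus $V_{ji}=H_j$, and the indices are paired off. Finally
$f_i(a)+f_j(a')=0$, so $X_j\cong-X_i$.
\end{proof}

Let $\W$ be the abelian group generated by the isomorphism classes $[X]$
of prime forms, with the relations $[X]+[-X]=0$. It is a direct sum of
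cyclic groups, one for each set $\{[X],[-X]\}$. The summand is $\Z_2$ if
$X\cong-X$, and is $\Z$ otherwise.

\begin{cor}\label{Hom}
There is a homomorphism $\Phi\colon\C\to\W$ such that $\Phi(K)=0$ if and
only if $X(K)$ is metabolic, and $\Phi(K)=[X(K)]$ whenever $X(K)$ is
prime.
\end{cor}

\begin{proof}
Given a weighted form $X$, remove subgroups until the result is minimal,
and split that into prime forms $X_1,\dots,X_n$. Set $[X]=\sum[X_i]$.
Suppose other choices lead to prime forms $X_j'$. Since $X\oplus-X$ is
metabolic, so is $\bigoplus X_i\oplus\bigoplus(-X_j')$, by (\ref{Remove}).
Theorem \ref{Pairing} then gives $\sum[X_i]=\sum[X_j']$, so $[X]$ is well
defined. The same argument applied to $X\oplus Y\oplus-(X\oplus Y)$ gives
$[X\oplus Y]=[X]+[Y]$. A sum of generators is zero in $\W$ exactly when
its terms pair off as in the theorem, so $[X]=0$ exactly when $X$ is
metabolic. Put $\Phi(K)=[X(K)]$. This is additive and vanishes on slice
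knots.
\end{proof}

\begin{cor}\label{Parity}
Let $K$ be any knot. If $X(K\#K)$ is not metabolic, then $K$ has infinite
order in $\C$. If $X(K)$ is not metabolic, then $K$ does not have odd
order.
\end{cor}

\begin{proof}
Every torsion element of $\W$ has order at most two.
\end{proof}

\section{Alternating Knots}

A {\em mutation} removes a ball that meets a knot in two arcs, and glues
it back after a half turn preserving the four endpoints as a set. Two
knots are {\em mutants} if they are related by a sequence of mutations,
with the orientations of the knots disregarded. Mutants have the same
oriented double branched cover.

\begin{thm}\label{Relations}
Let $K_1,\dots,K_n$ be prime alternating knots, each of square-free
determinant. Then $\Sigma(K_1\#\cdots\#K_n)$ bounds a smooth rational
homology ball if and only if the indices can be partitioned into pairs
$\{i,j\}$ such that $K_j$ is a mutant of $-K_i$. In particular, this
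condition holds if $K_1\#\cdots\#K_n$ is slice.
\end{thm}

\begin{thm}\label{Amph}
Let $K$ be an alternating knot of square-free determinant. If $K$ has
finite order in $\C$, then some mutant of $K$ is negative amphichiral.
\end{thm}

Mutation does not change a knot that has no essential Conway sphere. For
a nontrivial such knot, alternating and of square-free determinant, the
order is thus two if it is negative amphichiral, and infinite otherwise.

\subsection{Calculating the Weighted Form}

Let $L$ be a positive definite integral lattice of odd determinant, with
dual lattice $L^*$. There is a vector $w_L\in L$, unique modulo $2L$,
which is {\em characteristic}: $w_L\cdot v\equiv v\cdot v \pmod 2$ for all
$v\in L$. For a coset $x\in L^*/L$ define
\[ d_L(x)=\min_{u\in x}\frac{|w_L+2u|^2-\rk L}{4}. \]
The numbers being minimized are all congruent modulo 2, and it follows
that
\begin{equation}\label{Polar}
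d_L(x+y)-d_L(x)-d_L(y)+d_L(0)\equiv 2\,u\cdot v \pmod 2
\end{equation}
for $u\in x$ and $v\in y$. If $L$ is unimodular, Elkies proved that
$d_L(0)\leq0$, with equality only for the standard lattice \cite{E}.

Take a reduced alternating diagram of a nontrivial knot $K$, and color its
regions black and white so that all crossings have a fixed incidence type.
The {\em Tait graph} $G$ has a vertex for each black region and an edge
for each crossing. It is connected, has no loops or bridges, and has
$\det K$ spanning trees. The mirror diagram has the dual graph $G^*$ as
its Tait graph. If $K$ is prime, then $G$ is 2--connected.

Orient the edge set $E$ of $G$, and give $\Z^E$ its standard inner
product. The lattice $C$ of integral cuts and the lattice $F$ of integral
flows are orthogonal complements of each other in $\Z^E$. Neither contains
a vector of norm one, and passing to $G^*$ interchanges them. Let $\pi$ be
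orthogonal projection onto $C\otimes\R$. The maps $\pi$ and $1-\pi$
identify
\[ H=\Z^E/(C\oplus F) \]
with $C^*/C$ and with $F^*/F$. So $d_C$ and $d_F$ are both functions on
$H$, a group of order $\det K$.

We use two published results. The first is due to Ozsv\'ath and Szab\'o
\cite{OS2}: for the appropriate coloring convention, there is an
isomorphism $H^2(\Sigma(K))\cong H$ under which
$d(\Sigma(K),\s_0+x)=d_C(x)$. Thus
\[ X(K)=(H,\,d_C-d_C(0)), \qquad b([v],[v'])=\pi v\cdot\pi v' \bmod 1. \]
The second is due to Greene \cite{Gr}. Two graphs are {\em 2--isomorphic}
if some bijection of their edges preserves cycles. Primes will denote the
data of a second diagram.

\begin{thm}[Greene]\label{Greene}
Consider two connected reduced alternating diagrams. If there is a group
isomorphism $\theta\colon H\to H'$ with $d_{C'}\circ\theta=d_C$, then $G$
and $G'$ are 2--isomorphic. If $G$ and $G'$ are 2--isomorphic, then the
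diagrams are related by mutations.
\end{thm}

The next lemma is also in \cite{Gr}. We include a proof because the
precise identification of the two groups matters.

\begin{lem}\label{Dual}
As functions on $H$, $d_F=-d_C$.
\end{lem}

\begin{proof}
As $C\oplus F$ has odd index, $w_C+w_F$ is characteristic for $\Z^E$, so
its entries are odd. Fix a coset $x\in H$. Among the vectors
$\xi=w_C+w_F+2v$ with $v\in x$, the least norm is
$|E|+4(d_C(x)+d_F(x))$. Take $\xi$ of least norm, and reorient the edges
so that its entries are positive. Suppose $\xi_e\geq3$. In a directed
graph, every edge lies in a directed cycle or a directed cut. If $S$ is
such a set containing $e$, its indicator vector $1_S$ lies in $C\oplus F$,
and
\[ |\xi-2\cdot1_S|^2=|\xi|^2-4\sum_{e'\in S}(\xi_{e'}-1)<|\xi|^2. \]
This is a contradiction, so $|\xi|^2=|E|$.
\end{proof}

\begin{lem}\label{Torelli}
Let $K$ and $K'$ be alternating knots with $X(K)\cong X(K')$. Then their
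Tait graphs are 2--isomorphic, and $K$ and $K'$ are mutants.
\end{lem}

\begin{proof}
We are given an isomorphism $\theta\colon H\to H'$ with
$d_C-d_{C'}\circ\theta$ equal to a constant $c$. By Theorem \ref{Greene}
it is enough to show $c=0$. Let
\[ L=\{(u,v)\in C^*\oplus (F')^* \mid \theta[u]=[v]\}. \]
By (\ref{Polar}) and Lemma \ref{Dual}, $L$ is integral. It contains
$C\oplus F'$ with index $|H|$, so it is unimodular. That index is odd, so
we may take $w_L=(w_C,w_{F'})$. Hence
\[ d_L(0)=\min_{x\in H}\big(d_C(x)+d_{F'}(\theta x)\big)=c. \]
Elkies' theorem gives $c\leq0$, and exchanging $K$ with $K'$ gives
$c\geq0$.
\end{proof}

\begin{lem}\label{Indec}
If $K$ is a prime alternating knot, then $X(K)$ is not a direct sum of two
nonzero weighted forms.
\end{lem}

\begin{proof}
For a weighted form $(H,f)$ and $h\in H$, consider the second difference
\[ D_hf(x)=f(x+h)+f(x-h)-2f(x). \]
The definition of $b$ gives $D_hf(x)\equiv2b(h,h)\pmod 2$. We claim that
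$D_hf$ is not constant when $h\neq0$. It sums to zero over $H$, so if it
is constant, it is zero. Then $m\mapsto f(x+mh)$ is both affine and
periodic, hence constant, and $h=0$ by (\ref{NoPeriod}).

Now let $(H,f)=X(K)$, let $h=[e]$ be the class of an edge, and put
$\rho=|\pi e|^2$. Suppose $\xi=w_C+2u$ attains the minimum defining
$d_C(x)$. The vectors $\xi\pm2\pi e$ are candidates for $d_C(x\pm h)$, and
the parallelogram law gives $D_hd_C(x)\leq2\rho$. In the same way
$D_hd_F(x)\leq2(1-\rho)$. With Lemma \ref{Dual}, these say
\[ 2\rho-2\leq D_hf(x)\leq2\rho. \]
Also $D_hf(x)\equiv2\rho\pmod 2$. So $D_hf$ takes at most two values.

Suppose $X(K)=(H_1,f_1)\oplus(H_2,f_2)$ with both summands nonzero, and
write $[e]=(h_1,h_2)$. Then
\[ D_{[e]}f(x_1,x_2)=D_{h_1}f_1(x_1)+D_{h_2}f_2(x_2). \]
If $h_1$ and $h_2$ were both nonzero, each term would take at least two
values, and the sum at least three. So every edge class lies in $H_1$ or
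in $H_2$. Partition $E=E_1\cup E_2$ accordingly. The edge classes generate
$H$, so neither part is empty.

For $e\in E_1$ and $e'\in E_2$ we have $b([e],[e'])=0$, so the matrix
entry $\pi e\cdot e'=\pi e\cdot\pi e'$ is an integer. Its absolute value
is at most $1/2$, because $2\pi-1$ is an orthogonal transformation. It is
therefore zero. Thus $\pi$ preserves $\R^{E_1}$ and $\R^{E_2}$, and the
restriction of any flow to $E_1$ is again a flow. It follows that no cycle
of $G$ meets both $E_1$ and $E_2$. But any two edges of a 2--connected
graph lie on a common cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Relations}]
Each $X(K_i)$ is minimal, since $\det K_i$ is square-free. It is nonzero,
since a Tait graph with no loops or bridges has more than one spanning
tree. By Lemma \ref{Indec} it is prime. If the double branched cover of
the sum bounds a rational homology ball, then $\bigoplus X(K_i)$ is
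metabolic. Theorem \ref{Pairing} pairs the indices so that
$X(K_j)\cong X(-K_i)$, and Lemma \ref{Torelli} shows that $K_j$ is a
mutant of $-K_i$. Conversely, such a pairing exhibits the cover as
$Y\#-Y$, which bounds a rational homology ball.
\end{proof}

This proof uses the determinant only to know that the forms are minimal.
So Theorem \ref{Relations} holds for all prime alternating knots with
$X(K)$ minimal, a condition that can be checked from the Tait graph.

\begin{cor}\label{Regions}
Let $K$ be an alternating knot of square-free determinant. If a reduced
alternating diagram of $K$ has unequal numbers of black and white regions,
then $K$ has infinite order. This is the case whenever the crossing number
of $K$ is odd.
\end{cor}

\begin{proof}
The prime factors of $K$ are alternating \cite{Me}, and their determinants
are square-free, pairwise coprime and greater than one. If a multiple of
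$K$ is slice, Theorem \ref{Relations} can only pair a factor with another
copy of itself. So each factor is a mutant of its mirror image, and
$X(K)\cong X(-K)$. By Lemma \ref{Torelli}, the connected graphs $G$ and
$G^*$ are 2--isomorphic, and so have the same number of vertices. Euler's
formula then makes $|E|$ even.
\end{proof}

\subsection{Amphichiral Mutants}

To finish the proof of Theorem \ref{Amph} we must turn a 2--isomorphism
between $G$ and $G^*$ into a symmetry of a knot. Self-dual graphs were
analyzed by Servatius and Servatius \cite{SS}, and we use the same
decomposition into 3--connected pieces. The hypothesis on the determinant
is what makes the symmetry an involution reversing the knot. The facts we
need about matroids, including Whitney's theorems, are in \cite{Ox}.

\begin{lem}\label{Sym}
Let $K$ be a prime alternating knot of square-free determinant which is a
mutant of its mirror image. Then some alternating mutant of $K$ is
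negative amphichiral.
\end{lem}

\begin{proof}
Let $M$ be the cycle matroid of $G$. It is connected and has at least
three elements. Call a permutation of $E$ a {\em duality} if it is an
isomorphism from $M$ to $M^*$. By Lemma \ref{Torelli}, a duality $\phi$
exists.

{\em We may take $\phi$ to be an involution.} A 2--isomorphism is a
composite of Whitney flips and a graph isomorphism, and these preserve the
flow lattice once edges are suitably reoriented. So $\phi$ lifts to a
signed permutation $\psi$ of $\Z^E$ that interchanges $C$ and $F$. The
induced automorphism of $H$ takes $b$ to $-b$. As $H$ is cyclic, it is
multiplication by some $t$ with $t^2=-1$. Thus $\psi^2(e)+e\in C\oplus F$
for every edge $e$. If $\phi^2(e)\neq e$, this vector has norm two, so it
lies in $C$ or in $F$. Then $e$ and $\phi^2(e)$ are in series or in
parallel.

Consider the series classes and the parallel classes with more than one
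element. They are pairwise disjoint, since $M$ is connected and $|E|>2$.
We have shown that $\phi^2$ preserves each of them and fixes all remaining
edges, while $\phi$ interchanges the two kinds of class. Replace $\phi$ by
$\phi^{-1}$ on the parallel classes. This changes $\phi$ by a permutation
within those classes, which is an automorphism of $M$. The new duality is
an involution.

{\em The involution $\phi$ preserves no edge, and no side of a
2--separation.} If $\phi(e)=e$, then $B\mapsto E\setminus\phi(B)$ is a
bijection from the spanning trees containing $e$ to those avoiding $e$.
That is impossible, as $\det K$ is odd. So every invariant subset
$A\subset E$ has even size. The rank functions of $M$ and $M^*$ satisfy
$r(A)=r^*(A)$ on such a set. If $A$ were a side of a 2--separation, we
would have $r(A)+r^*(A)=|A|+1$, and $|A|$ would be odd.

{\em A symmetric core.} By the theorem of Cunningham and Edmonds
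\cite{CE}, $M$ is uniquely a 2--sum, along a tree, of circuits, cocircuits
and 3--connected matroids, each with at least three elements, with no two
circuits and no two cocircuits adjacent. Every edge of the tree displays a
2--separation. The decomposition of $M^*$ is obtained by dualizing each
piece. So $\phi$ acts on the tree, with square the identity, and it either
reverses an edge or fixes a vertex.

In the first case $M$ is the 2--sum of a matroid and its dual. Let $G_0$
consist of two vertices joined by two edges. Its medial graph is the usual
projection of the Hopf link. There is a half turn $g$ of $S^2$ which
preserves that projection, and interchanges both the two crossings and the
two colors.

In the second case $\phi$ induces an involutive duality of the piece $M_0$
at the fixed vertex. By the previous step it fixes no element of $M_0$. A
circuit or cocircuit with at least three elements is not self-dual, so
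$M_0$ is the matroid of a simple 3--connected plane graph $G_0$. By
Whitney's theorems the duality is induced by a homeomorphism $g$ of $S^2$
interchanging $G_0$ and $G_0^*$. We take $g$ simplicial on the barycentric
subdivision. Then $g^2$ preserves every edge of $G_0$, hence every vertex
and face, and is the identity.

In both cases we have an involution $g$ of $S^2$ which preserves the
medial graph of $G_0$, interchanges the colors, and fixes no crossing.
Moreover $M$ is obtained from the matroid of $G_0$ by 2--sums with planar
matroids $M_e$ at some of the edges $e$, and $M_{g(e)}\cong M_e^*$ by an
isomorphism respecting the elements used in the 2--sums.

{\em The knot.} From each such pair $\{e,g(e)\}$ choose one edge $e$, and
replace the corresponding crossing by a tangle projection whose Tait graph
effects the 2--sum with $M_e$. Replace the crossing $g(e)$ by the image of
this tangle under $g$. Since $g$ interchanges the colors, that effects the
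2--sum with $M_e^*$. The resulting projection is invariant under $g$, and
its Tait graph has matroid $M$. Make it alternating according to our
coloring convention. By Theorem \ref{Greene} we obtain a mutant $K'$ of
$K$.

Regard $S^3$ as the suspension of $S^2$. Of the two suspensions of $g$,
one preserving and one exchanging the hemispheres, let $\hat g$ be the one
that reverses the orientation of $S^3$. The incidence type of a crossing
changes when the orientation is reversed, and changes again when the
colors are interchanged. So the involution $\hat g$ preserves $K'$. If it
also preserved the orientation of $K'$, then $K'$ would be strongly
positive amphichiral, and its Alexander polynomial would be a square by
the theorem of Hartley and Kawauchi \cite{HK}. But $\det K'=\det K$ is not
a square. Therefore $\hat g$ reverses $K'$, and $K'$ is negative
amphichiral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Amph}]
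As in the proof of Corollary \ref{Regions}, every prime factor of $K$ is a
mutant of its own mirror image. By Lemma \ref{Sym} each factor has a
negative amphichiral mutant. The sum of these knots is negative
amphichiral and is a mutant of $K$.
\end{proof}

Consider the prime alternating knots of square-free determinant up to
mutation and reflection, and choose one oriented knot from each class. If
the knots in a class are mutants of their mirror images, use Lemma
\ref{Sym} to choose a negative amphichiral one. Call the resulting set
$\mathcal S$.

\begin{cor}\label{Summand}
The set $\mathcal S$ generates a direct summand of $\C$. This summand is
the direct sum of a copy of $\Z_2$ for each negative amphichiral member of
$\mathcal S$ and a copy of $\Z$ for every other member.
\end{cor}

\begin{proof}
For $K\in\mathcal S$ the form $X(K)$ is prime. By Lemma \ref{Torelli}, the
elements $\Phi(K)$ generate distinct cyclic summands of $\W$, and
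$\Phi(K)$ has order two exactly when $K$ is a mutant of its mirror image.
In that case $K$ has order two by our choice. So $\Phi$, followed by
projection to these summands, restricts to an isomorphism on the subgroup
generated by $\mathcal S$.
\end{proof}

Both kinds of summand occur infinitely often. For each odd prime $p$ the
$(2,p)$ torus knot gives a copy of $\Z$. For each prime
$p\equiv1\pmod 4$, the two--bridge knot $p/q$ with $q^2\equiv-1\pmod p$
gives a copy of $\Z_2$.

\subsection{Example: The Knot $8_{13}$}

The knot $8_{13}$ is worked out in \cite{T}, where polynomials over the
29th cyclotomic field show that it does not have order two. It is the
two--bridge knot $29/11$, and
\[ \frac{29}{11}=3-\cfrac{1}{3-\cfrac14}. \]
Its eight--crossing alternating diagram therefore has a Goeritz lattice of
rank three, so it has four regions of one color and six of the other. Its
determinant is prime. By Corollary \ref{Regions} it has infinite order.

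Sixteen of the twenty--one knots considered in \cite{T} are alternating
with square-free determinant. They are listed here with their
determinants.
\[
\begin{array}{c|cccccccc}
K & 8_1 & 8_{13} & 9_{14} & 9_{19} & 9_{30} & 9_{33} & 10_1 & 10_{13}\\
\det K & 13 & 29 & 37 & 41 & 53 & 61 & 17 & 53\\
\hline
K & 10_{26} & 10_{28} & 10_{34} & 10_{58} & 10_{60} & 10_{91}
  & 10_{102} & 10_{119}\\
\det K & 61 & 53 & 37 & 65 & 85 & 73 & 73 & 101
\end{array}
\]
All are chiral, and mutation does not change a prime knot of ten or fewer
crossings. Each was already known to have infinite order \cite{T,Li,Co}.
Corollary \ref{Summand} shows, with no further calculation, that they are
a basis of a direct summand $\Z^{16}$ of $\C$, although each has order two
in the algebraic concordance group.

\end{document}
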